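\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\pl}{\pi_{\mathrm{link}}}

\title{Exact Tur\'an densities of daisies\\ and F\"uredi's $t$-partite link problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and S\'os conjectured that a $3$-graph with bipartite links has
asymptotic density at most $1/4$, and F\"uredi asked for the maximum density
when the links are $t$-partite. Yang recently disproved the conjecture.
We prove that its natural analogue is true for every $t\ge100$, even if the
links are only assumed to be $K_{t+1}$-free. Such a $3$-graph on $n$ vertices
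has at most
\[
\frac{(t-1)^2}{t^2-t+2}\cdot\frac{n^3-n}{6}
\]
edges, and equality holds exactly for the balanced iterated blow-ups of the
non-collinear triples of projective planes of order $t-1$.
In particular, for $q\ge99$ the $3$-uniform daisy $J_{q+2}$ has Tur\'an
density $q^2/(q^2+q+2)$ if and only if a projective plane of order $q$ exists.
This solves F\"uredi's problem and the Tur\'an problem for $3$-uniform daisies
in infinitely many cases. In these cases we also determine the recursive
structure of the extremal $3$-graphs for all large $n$.
\end{abstract}

\section{Introduction}

A \emph{$3$-graph} is a $3$-uniform hypergraph, and $|H|$ denotes the number of
edges of $H$. The \emph{link} $L_x$ of a vertex $x$ is the graph of pairs $yz$
with $xyz\in H$. Erd\H{o}s and S\'os conjectured that an $n$-vertex $3$-graph
with bipartite links has fewer than $n^3/24$ edges \cite[p.~328]{FF}.
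In 2004 F\"uredi asked for the limiting maximum edge density $\pl(t)$ of
$3$-graphs whose links are all $t$-partite \cite[Problem~14]{MPS}.
Yang \cite{Yang} recently disproved the Erd\H{o}s--S\'os conjecture by showing
that $\pl(2)\ge0.250000356$.

There is a closely related Tur\'an problem. The \emph{daisy} $J_k$ is the
$3$-graph on $\{0,1,\dots,k\}$ with edges $0ij$ for $1\le i<j\le k$.
A $3$-graph is $J_{t+1}$-free if and only if all its links are $K_{t+1}$-free.
Hence $\pl(t)\le\pi(J_{t+1})$, where $\pi(F)$ is the Tur\'an density of $F$,
that is, the limiting maximum edge density of $F$-free hypergraphs.

Throughout the paper we write
\[
q=t-1,\qquad N=q^2+q+1,\qquad \tau=1-\frac1t,\qquad
\rho=\frac{(t-1)^2}{t^2-t+2}=\tau\,\frac{N-1}{N+1}.
\]
Since $N-1=tq=\tau t^2$, we have
\begin{equation}\label{eq:rho}
\rho=1-\frac1t-\frac{2}{t^2}\cdot\frac{N-1}{N+1}>\tau-\frac2{t^2}.
\end{equation}

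\subsection*{The construction}

Let $P$ be a $3$-graph on $[k]$, and let $H_1,\dots,H_k$ be $3$-graphs on
disjoint sets $V_1,\dots,V_k$. The \emph{substitution} $P[H_1,\dots,H_k]$
consists of the edges of the $H_i$ and of all triples that meet each of
$V_i,V_j,V_l$ for some $ijl\in P$.

A \emph{plane $3$-graph} is the $3$-graph of non-collinear triples of a
projective plane of order $q$. It has $N$ vertices and each pair lies in $q^2$
edges. So it has $N(N-1)q^2/6=\rho(N^3-N)/6$ edges. Its links are $t$-partite,
because every point lies on $t$ lines.

A \emph{tower} of height $0$ is a single vertex. A tower of height $j+1$ is a
$3$-graph $P[H_1,\dots,H_N]$, where $P$ is a plane $3$-graph and the $H_i$ are
towers of height $j$. The planes used need not be isomorphic.
Towers have $t$-partite links. For $n=Na$ we have
\begin{equation}\label{eq:tower}
|P|\,a^3+N\cdot\frac{\rho(a^3-a)}6=\frac{\rho(n^3-n)}6,
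\end{equation}
so a tower on $n$ vertices has $\rho(n^3-n)/6$ edges. This construction is due
to Goldwasser (see \cite{HHLZZ}). For $t=2$, with a triangle in the role of the
plane, it is the iterated blow-up of an edge. It then has $(n^3-n)/24$ edges,
matching the Erd\H{o}s--S\'os conjecture.

\subsection*{Previous results}

Goldwasser's construction gives $\pl(t)\ge\rho$ when $q$ is a prime power.
Bollob\'as, Leader and Malvenuto \cite{BLM} conjectured that $\pi(J_4)=1/2$,
which is the value of $\rho$ for $t=3$.

Tur\'an's theorem, applied to the links, gives $\pi(J_{t+1})\le1-1/t$.
Hou, Hou, Liu, Zeng and Zhang \cite{HHLZZ} improved this to
\[
\pi(J_{t+1})\le1-\frac1t-\frac1{12t^2}.
\]
Two related problems have been solved for prime powers $q$. Van der Pol, Walsh
and Wigal \cite{PWW} solved the problem restricted to basis hypergraphs of
matroids, and Luo \cite{Luo} solved the positive codegree version. In both, the
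non-iterated blow-up of the projective geometry is optimal. Luo's inequalities,
combined with the Cauchy--Schwarz inequality, also give
\[
\pi(J_{t+1})\le\frac{q^2}{q^2+q+1}=1-\frac1t-\frac{1+o(1)}{t^2}.
\]
This is the best bound for large $t$ that we know how to extract from the
literature. To our knowledge, neither $\pl(t)$ nor $\pi(J_{t+1})$ was known for
any $t\ge2$.

\subsection*{New results}

We show that Goldwasser's construction, which is not optimal for $t=2$ by
Yang's example, is exactly optimal for large $t$.

\begin{theorem}\label{thm:density}
Let $t\ge100$. If a projective plane of order $t-1$ exists, in particular if
$t-1$ is a prime power, then
\[
\pl(t)=\pi(J_{t+1})=\frac{(t-1)^2}{t^2-t+2}.
\]
Otherwise $\pl(t)\le\pi(J_{t+1})<\dfrac{(t-1)^2}{t^2-t+2}$.
\end{theorem}

The bound has a sharp form that holds for every number of vertices.

\begin{theorem}\label{thm:finite}
Let $t\ge100$ and $n\ge1$. Every $J_{t+1}$-free $3$-graph $H$ on $n$ vertices
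satisfies $|H|\le\rho(n^3-n)/6$. Equality holds if and only if $H$ is a tower.
\end{theorem}

From now on, $\mathcal C$ denotes either the class of $J_{t+1}$-free
$3$-graphs or the class of $3$-graphs with $t$-partite links. Let $f(n)$ be the
maximum number of edges in an $n$-vertex member of $\mathcal C$. The members
attaining this maximum are called \emph{extremal}.

\begin{theorem}\label{thm:structure}
Let $t\ge100$, and suppose that a projective plane of order $t-1$ exists.
Then $f(n)=\rho n^3/6-O(n\log n)$. For all sufficiently large $n$, every
extremal $n$-vertex member of $\mathcal C$ has the form $P[H_1,\dots,H_N]$,
where $P$ is a plane $3$-graph and each $H_i$ is extremal and has
$\lfloor n/N\rfloor$ or $\lceil n/N\rceil$ vertices.
\end{theorem}

For a graph $G$, the \emph{suspension} $S^r(G)$ is the $r$-graph obtained by
adding the same $r-2$ new vertices to every edge. Thus $J_k=S^3(K_k)$.

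\begin{corollary}\label{cor:susp}
Let $t\ge100$ with $t-1$ a prime power, and let $G$ be any graph of chromatic
number $t+1$. Then $\pi(S^3(G))=\rho$. For every $r\ge3$,
\[
\pi(S^r(G))=1-\frac1t-\frac2{t^2}+O(t^{-3}),
\]
with an absolute implied constant.
\end{corollary}

\subsection*{Idea of the proof}

Call two vertices close if their codegree is at most $0.95n$. Consider the ideal
case in which closeness is an equivalence relation with classes of size $cn$,
and no edge meets exactly two classes. Tur\'an's theorem in the links then
bounds the density by
\[
\tau(1-c)^2+\pi(J_{t+1})\,c^2 .
\]
So we need to show that $c\ge1/N$. We do this by counting $4$-sets that span
exactly two edges. The links of two vertices $u,w$ essentially cut the set
$\{x:uwx\in H\}$ into a $q\times q$ grid, and this forces many such $4$-sets.
Each of them appears in a link as an edge together with a vertex adjacent to
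neither end. A nearly extremal $K_{t+1}$-free graph has that many such triples
only if it has enough vertices of low degree. We will see that every departure
from the ideal case loses more in one estimate than it gains in the other.

Applying Tur\'an's theorem in one link to a colour class of another is an idea
that appears in \cite{HHLZZ}. The graphs induced by the links of $u$ and $w$ on
$\{x:uwx\in H\}$ are also central in \cite{Luo}. The passage from the density
to the exact structure follows Simonovits' stability method \cite{Sim}.

\section{Preliminaries}

The class $\mathcal C$ is closed under taking subgraphs. By averaging,
$f(n)/\binom n3$ is non-increasing. We denote its limit by $\pi_{\mathcal C}$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] The class $\mathcal C$ is closed under substitution.
\item[(b)] In an extremal $n$-vertex member of $\mathcal C$, any two vertex
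degrees differ by at most $n$.
\item[(c)] Every $k$-vertex $H\in\mathcal C$ satisfies
$6|H|\le\pi_{\mathcal C}(k^3-k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In $P[H_1,\dots,H_k]$, the link of $x\in V_i$ is the vertex-disjoint union
of its link in $H_i$ and a blow-up of the link of $i$ in $P$.

(b) Deleting a vertex $x$ and duplicating another vertex $y$ gives a member of
$\mathcal C$, by (a). It has at least $|H|-\deg x+\deg y-n$ edges.

(c) We may assume $k\ge2$. Put $H^{(1)}=H$ and
$H^{(j+1)}=H[H^{(j)},\dots,H^{(j)}]$. Then $H^{(j)}\in\mathcal C$ has $k^j$
vertices, and by induction
\begin{equation}\label{eq:iterate}
|H^{(j)}|=|H|\,\frac{k^{3j}-k^j}{k^3-k}.
\end{equation}
Now let $j\to\infty$.
\end{proof}

\paragraph{Conventions.}
Fix an $n$-element set $V$. The \emph{measure} of $A\subseteq V^k$ is
$\mu(A)=|A|/n^k$, and $\E$ denotes the average over a uniformly random vertex.
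When we take measures, tuples are ordered and may have repeated entries.
A tuple with a repeated entry is never an edge. In particular, in a graph the
pair $vv$ is a \emph{non-edge}, and $v$ is a \emph{non-neighbour} of itself.

For a graph on a subset of $V$, let $e(A,B)$ be the measure of the set of
adjacent pairs in $A\times B$, and let $e(A)=e(A,A)$. Tur\'an's theorem gives
$e(A)\le(1-1/k)\mu(A)^2$ whenever $A$ spans no $K_{k+1}$.

\begin{lemma}\label{lem:graph}
Let $\Gamma$ be a $K_{t+1}$-free graph on a set $F\subseteq V$ of measure
$m>0$, and write $e(F)=\tau m^2-\delta$.
\begin{enumerate}
\item[(a)] There is a set $U\subseteq F$ with $\mu(F\setminus U)\le4t\delta/m$
that is a disjoint union of at most $t$ independent sets, each of measure at
most $2m/t$.
\item[(b)] There are symmetric sets $X,Y\subseteq F^2$ with $\mu(X)\le2\delta$
and $\mu(Y)\le\delta$ that have the following property. If $u,w,y\in F$, the
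pair $uw$ is an edge, and $yu,yw$ are non-edges, then $yu\in X$ or $yw\in X$ or
$uw\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By rescaling the measure we may assume that $F=V$ and $m=1$. Let $D(v)$ be
the set of non-neighbours of $v$, and put $s(v)=t\mu(D(v))>0$. Then
$\E s=1+t\delta$. Choose a clique $I$, possibly empty, that maximises
\[
\Phi(I)=\sum_{i\in I}\bigl(4-s(i)\bigr).
\]

We bound $\Phi(I)$ from below as in the random-order proof of the Caro--Wei
bound \cite{AS}. In a uniformly random ordering of $V$, the vertices $v$ that
come first in $D(v)$ form a clique. A given $v$ is in this clique with
probability $1/|D(v)|$. Hence $\Phi(I)\ge t\,\E[(4-s)/s]$.
Put $k(v)=|I\cap D(v)|$. Since $|I|\le t$,
\begin{equation}\label{eq:k}
\E k=\frac1t\sum_{i\in I}s(i)=\frac{4|I|-\Phi(I)}t\le5-4\,\E\frac1s.
\end{equation}

Let $Z=\{v:s(v)\ge2\}$. For $i\in I$ let
$U^i=\{v\notin Z:I\cap D(v)=\{i\}\}$, and let $U$ be the union of these sets.
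If $v,v'\in U^i$ were adjacent, then $(I\setminus\{i\})\cup\{v,v'\}$ would be a
clique, and its value would exceed $\Phi(I)$ by $4-s(v)-s(v')+s(i)>0$.
So $U^i$ is independent. It is contained in $D(v)$ for each $v\in U^i$, and
hence has measure at most $2/t$.

If $k(v)=0$, then $v$ can be added to $I$, so $s(v)\ge4$ and $v\in Z$.
Considering the cases $k=0$, $k=1$ and $k\ge2$, we get the pointwise bounds
\[
\mathbf 1_{V\setminus U}\le k-1+2\cdot\mathbf 1_Z
\le k-1+4\Bigl(s-2+\frac1s\Bigr).
\]
Averaging and using \eqref{eq:k} gives
$\mu(V\setminus U)\le4(\E s-1)=4t\delta$.

(b) F\"uredi \cite{Fur} proved the following: a $K_{t+1}$-free graph with $p$
fewer edges than the $t$-partite Tur\'an graph of the same order can be made
$t$-partite by deleting at most $p$ edges. So $F$ has a partition into at most
$t$ parts such that the set $Y$ of edges inside parts has measure at most
$\delta$. Let $X$ be the set of non-edges between different parts. Then
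\[
\mu(X)\le\tau m^2-\bigl(e(F)-\mu(Y)\bigr)\le2\delta .
\]
If the non-edges $yu,yw$ are both outside $X$, then $u,w,y$ lie in one part,
and so $uw\in Y$.
\end{proof}

\section{The main inequality}\label{sec:main}

For the rest of the paper $t\ge100$, so $\tau\ge0.99$. We write
$\pi=\pi(J_{t+1})$.

Let $H$ be a $3$-graph on $V$. We regard $L_x$ as a graph on $V$ in which $x$ is
isolated, and we write $e_x$ for the function $e$ of this graph. Put
\[
\lambda=\frac{6|H|}{n^3}=\E\,e_x(V).
\]
Call $H$ \emph{admissible} if it is $J_{t+1}$-free, $n\ge10^4$, and
$e_x(V)\ge\tau-2/t^2$ for every $x$. By Lemma~\ref{lem:basic}(b) and
\eqref{eq:rho},
\begin{equation}\label{eq:adm}
\text{if $\pi_{\mathcal C}\ge\rho$, then all sufficiently large extremal
members of $\mathcal C$ are admissible.}
\end{equation}

In this section $H$ is admissible. Call $x$ and $y$ \emph{close}, and write
$x\sim y$, if
\[
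\mu\{z:xyz\in H\}\le0.95 .
\]
This relation is symmetric and reflexive. Define
\[
C_x=\{y:y\sim x\},\qquad F_x=V\setminus C_x,\qquad
c_x=\mu(C_x),\qquad m_x=1-c_x .
\]

\begin{lemma}\label{lem:small}
We have $c_x\le0.003$ for every $x$.
\end{lemma}

\begin{proof}
Otherwise, as $n\ge10^4$, some $A\subseteq C_x$ has measure
$a\in[0.0029,0.003]$. Applying Tur\'an's theorem to $L_x[V\setminus A]$ gives
\[
e_x(V)\le\tau(1-a)^2+1.9a\le\tau-a(2\tau-1.9-a)\le\tau-0.077a<\tau-0.0002 .
\]
This contradicts admissibility, since $2/t^2\le0.0002$.
\end{proof}

We measure the distance from the ideal case by three non-negative quantities.
Put $\delta_x=\tau m_x^2-e_x(F_x)$, which is non-negative by Tur\'an's theorem,
and let
\[
\delta=\E\,\delta_x,\qquad b=\E\,e_x(C_x,F_x),\qquad
W=\mu\{(u,x,y):x,y\in C_u,\ x\not\sim y\}.
\]
Splitting each link according to $C_x$ and $F_x$ gives
\begin{equation}\label{eq:split}
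\lambda=\E[\tau m_x^2]-\delta+2b+\E\,e_x(C_x).
\end{equation}
For each $x$, apply Lemma~\ref{lem:graph} to $L_x[F_x]$, and denote the
resulting sets by $U_x,X_x,Y_x$. We call the independent sets that form $U_x$
its \emph{classes}. Each class has measure at most $2/t\le0.02$.

\subsection{Counting four-vertex configurations}

Define
\[
\psi(c)=\tau c(1-c)^2-\frac{(1-c)^3}{t^2}=\frac{(1-c)^2(Nc-1)}{t^2}.
\]
The next lemma is the precise form of the statement that $c\ge1/N$.

\begin{lemma}\label{lem:count}
We have $\E\,\psi(c_x)\ge1.013\,b-0.42\,\delta$.
\end{lemma}

\begin{proof}
Let $Q$ be the set of $(u,w,x,y)\in V^4$ such that
\[
w\in U_u,\qquad x,y\text{ lie in one class of }U_u,\qquad
uwx,\,uwy\in H,\qquad wxy\notin H .
\]

\emph{Lower bound on $\mu(Q)$.}
Fix $u$ and $w\in U_u$. The neighbours of $w$ in $L_u[U_u]$ avoid the class of
$w$. The other classes therefore split them into $q$ sets $S_1,\dots,S_q$, some
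possibly empty. Let $\sigma(w)=\sum_i\mu(S_i)$.

In $L_w$, the vertex $u$ is adjacent to every vertex of $S_i$. So $L_w[S_i]$ is
$K_{q+1}$-free, and its non-edges have measure at least $\mu(S_i)^2/q$.
Each such non-edge $xy$ gives a quadruple $(u,w,x,y)\in Q$. These pairs $xy$
have total measure at least
\[
\sum_{i=1}^q\frac{\mu(S_i)^2}q\ge\frac{\sigma(w)^2}{q^2}.
\]
We have $\frac1n\sum_{w\in U_u}\sigma(w)=e_u(U_u)$ and $\mu(U_u)\le m_u$.
By the Cauchy--Schwarz inequality,
\[
\mu(Q)\ge\E\,\frac{e_u(U_u)^2}{q^2m_u}.
\]
Lemma~\ref{lem:graph}(a) gives
\[
e_u(U_u)\ge e_u(F_u)-2m_u\,\mu(F_u\setminus U_u)\ge\tau m_u^2-(8t+1)\delta_u .
\]
Now apply $z^2\ge2Az-A^2$ with $z=e_u(U_u)$ and $A=\tau m_u^2$. As
$\tau=q/t$ and $m_u\le1$, we obtain
\begin{equation}\label{eq:Qlower}
\mu(Q)\ge\frac{\E\,m_u^3}{t^2}-\frac{2(8t+1)}{t(t-1)}\,\delta
\ge\frac{\E\,m_u^3}{t^2}-0.17\,\delta .
\end{equation}

\emph{Upper bound on $\mu(Q)$.}
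Let $(u,w,x,y)\in Q$. Since $x\in U_u\subseteq F_u$, we have $u\in F_x$.
Since the classes of $U_u$ are independent in $L_u$, we have $uxy\notin H$.
Thus, in $L_x$, the pair $uw$ is an edge and $yu,yw$ are non-edges.
There are three cases.

\emph{Case 1: $w\in C_x$.} The possible triples $(x,w,u)$ have measure at most
$b$. Given such a triple, $y$ lies in the class of $U_u$ containing $x$.
This case contributes at most $0.02\,b$.

\emph{Case 2: $w,y\in F_x$.} By Lemma~\ref{lem:graph}(b), we have $yu\in X_x$
or $yw\in X_x$ or $uw\in Y_x$. Once $x$ and this pair are chosen, the remaining
vertex is a non-neighbour in $L_x$ of a specified vertex of $F_x$. It therefore
lies in a set of measure less than $0.05$. This case contributes at most
$0.05(2\delta+2\delta+\delta)=0.25\,\delta$.

\emph{Case 3: $w\in F_x$ and $y\in C_x$.} Fix $x$ and $y$. Let
$\beta=\beta(x,y)\le0.95$ be the measure of the set of neighbours of $y$ in
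$L_x$ that lie in $F_x$. The edge $uw$ of $L_x$ lies in the rest of $F_x$.
By Tur\'an's theorem, the possible pairs $(u,w)$ have measure at most
\[
\tau(m_x-\beta)^2=\tau m_x^2-\tau(2m_x-\beta)\beta\le\tau m_x^2-1.033\,\beta .
\]
Here we used $\tau(2m_x-\beta)\ge0.99\,(1.994-0.95)>1.033$.
Since $n^{-2}\sum_{x\sim y}\beta(x,y)=b$, this case contributes at most
$\E[\tau c_xm_x^2]-1.033\,b$.

Altogether, $\mu(Q)\le\E[\tau c_xm_x^2]-1.013\,b+0.25\,\delta$.
Comparing this with \eqref{eq:Qlower} proves the lemma.
\end{proof}

\subsection{Edges among close vertices}

We first show that closeness is nearly transitive.

\begin{lemma}\label{lem:W}
We have $W\le0.0032\,(2b+5\delta)$.
\end{lemma}

\begin{proof}
Consider the quadruples $(u,x,y,w)$ such that
\[
x,y\in C_u,\qquad x\not\sim y,\qquad xyw\in H,\qquad
w\notin C_u\cup C_x\cup C_y .
\]
By Lemma~\ref{lem:small}, they have measure at least $(0.95-0.009)W=0.941\,W$.

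If $uxw\in H$, then $(u,x,w)$ lies in a set of measure $b$, and $y\in C_u$.
So these quadruples have measure at most $0.003\,b$. The same holds for those
with $uyw\in H$.

For every other quadruple, $xy$ is an edge of $L_w[F_w]$ and $ux,uy$ are
non-edges of this graph. Hence $ux\in X_w$ or $uy\in X_w$ or $xy\in Y_w$.
Once $w$ and this pair are chosen, the remaining vertex is close to a specified
vertex. These quadruples therefore have measure at most $0.003\cdot5\delta$.

Thus $0.941\,W\le0.003\,(2b+5\delta)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:inside}
We have $\E\,e_x(C_x)\le\pi\,\E\,c_x^2+3W$.
\end{lemma}

\begin{proof}
Let $u\sim v$, and put $M=\max(c_u,c_v)$. Note that $c_u,c_v>0$. Since
$e_u(C_u)\le c_u^2$,
\[
\frac{e_u(C_u)}{c_u}-\frac{e_u(C_u)}M\le M-c_u\le\mu(C_v\setminus C_u).
\]
Also $e_u(C_u)\le e_u(C_v)+2c_u\,\mu(C_u\setminus C_v)$. Together these give
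\[
\frac{e_u(C_u)}{c_u}\le\frac{e_u(C_v)}{c_v}
+2\mu(C_u\setminus C_v)+\mu(C_v\setminus C_u).
\]
Sum this over all ordered close pairs $(u,v)$ and divide by $n^2$. The left
side becomes $\E\,e_u(C_u)$, and the last two terms become $2W+W$.
For each $v$, Lemma~\ref{lem:basic}(c) gives
\[
\frac1n\sum_{u\in C_v}e_u(C_v)=\frac{6\,|H[C_v]|}{n^3}\le\pi c_v^3 .
\]
So the first term on the right contributes at most $\pi\,\E\,c_v^2$.
\end{proof}

\subsection{Combining the estimates}

\begin{proposition}\label{prop:main}
Every admissible $3$-graph satisfies
\[
\lambda+\frac{\delta}{10}+\frac b{200}+\frac{\E(Nc_x-1)^2}{t^2(N+1)}
\le\rho+(\pi-\rho)\,\E\,c_x^2 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:split} and Lemmas \ref{lem:W} and~\ref{lem:inside},
\begin{equation}\label{eq:lambda}
\lambda\le\E\bigl[\tau(1-c_x)^2+\rho c_x^2\bigr]+(\pi-\rho)\,\E\,c_x^2
+2.0192\,b-0.952\,\delta .
\end{equation}
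Put $\kappa=2N/(N+1)$. As $N\ge9901$, we have $1.999<\kappa<2$.
Using $\rho=\tau(N-1)/(N+1)$ and $\tau t^2=N-1=N(1-c)+(Nc-1)$, we get the
identity
\[
\rho-\tau(1-c)^2-\rho c^2=\frac{2\tau(1-c)(Nc-1)}{N+1}
=\kappa\,\psi(c)+\frac{2(1-c)(Nc-1)^2}{t^2(N+1)} .
\]
By Lemma~\ref{lem:count}, $\kappa\,\E\,\psi(c_x)\ge2.0249\,b-0.84\,\delta$.
Since $2(1-c_x)\ge1$, it follows that
\[
\E\bigl[\tau(1-c_x)^2+\rho c_x^2\bigr]
\le\rho-2.0249\,b+0.84\,\delta-\frac{\E(Nc_x-1)^2}{t^2(N+1)} .
\]
Substitute this into \eqref{eq:lambda}. The coefficients of $b$ and $\delta$
become $-0.0057$ and $-0.112$, which proves the proposition.
\end{proof}

\begin{corollary}\label{cor:upper}
For every $t\ge100$ we have $\pi(J_{t+1})\le\rho$.
\end{corollary}

\begin{proof}
Suppose that $\pi>\rho$. By \eqref{eq:adm}, large extremal $J_{t+1}$-free
$3$-graphs are admissible, and for them $\lambda\to\pi$ as $n\to\infty$.
Proposition~\ref{prop:main} and Lemma~\ref{lem:small} then give
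$\pi-\rho\le0.003^2(\pi-\rho)$, a contradiction.
\end{proof}

\section{Recovering the projective plane}

In this section and in the proof of Theorem~\ref{thm:structure}, implied
constants depend only on $t$.

Let $P$ be a $3$-graph on $[N]$, and let $V=V_1\cup\dots\cup V_N$ be a partition
of the vertex set of $H$. Put $H^*=P[H[V_1],\dots,H[V_N]]$. We call the triples
in $H\setminus H^*$ \emph{bad} and those in $H^*\setminus H$ \emph{missing}.

\begin{proposition}\label{prop:stab}
For every $t\ge100$ there is $\eta_0>0$ with the following property. Let $H$ be
admissible, and suppose that $\eta:=\rho-\lambda\le\eta_0$. Then there are a
plane $3$-graph $P$ on $[N]$ and a partition $V=V_1\cup\dots\cup V_N$ such that
$\mu(V_i)=1/N+O(\sqrt\eta)$ for all $i$, and only $O(\eta n^3)$ triples are bad
or missing.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}(c) and Corollary~\ref{cor:upper}, $\eta>0$.
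Proposition~\ref{prop:main}, Corollary~\ref{cor:upper} and Lemma~\ref{lem:W}
give
\begin{equation}\label{eq:errors}
\delta+b+W+\E(Nc_x-1)^2=O(\eta).
\end{equation}
Throughout the proof we take $\eta_0$ sufficiently small.

\emph{Step 1: the partition.}
Let $\omega(v)$ be the measure of the set of $(x,y)$ such that exactly two of
the pairs $vx,vy,xy$ are close. Then $\E\,\omega=3W$. The non-close pairs in
$C_v\times C_v$ and the close pairs in $C_v\times F_v$ are all counted by
$\omega(v)$. Call $v$ \emph{good} if
\[
|Nc_v-1|\le K\sqrt\eta\qquad\text{and}\qquad\omega(v)\le K\eta .
\]
By \eqref{eq:errors} and Markov's inequality, we can choose $K=K(t)$ so that the
vertices that are not good have measure at most $1/(10N)$.

We choose good vertices $v_1,\dots,v_N$ in turn. Suppose that $j<N$ have been
chosen, and put $A_j=C_{v_1}\cup\dots\cup C_{v_j}$, with $A_0=\emptyset$.
Then $\mu(A_j)\le1-1/(2N)$, so the good vertices outside $A_j$ have measure at
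least $1/(3N)$. The close pairs in $A_j\times(V\setminus A_j)$ have measure at
most $jK\eta$. By averaging, there is a good vertex $v_{j+1}\notin A_j$ with
$\mu(C_{v_{j+1}}\cap A_j)=O(\eta)$.

The sets $V_j=C_{v_j}\setminus A_{j-1}$ are disjoint and have measure
$1/N+O(\sqrt\eta)$. So the set $R$ of remaining vertices has measure
$O(\sqrt\eta)$. Each $x\in R$ therefore satisfies $c_x<1/(2N)$ or
$\mu(C_x\setminus R)\ge1/(3N)$. The vertices of the first kind have measure
$O(\eta)$ by \eqref{eq:errors}. So do those of the second kind, because the
close pairs in $(V\setminus R)\times R$ have measure at most $NK\eta$.
Hence $\mu(R)=O(\eta)$.

Add $R$ to $V_1$. Since the $v_j$ are good, the relations ``$x\sim y$'' and
``$x$ and $y$ lie in the same part'' now agree outside a set of pairs of measure
$O(\eta)$. As $b=O(\eta)$, only $O(\eta n^3)$ edges meet exactly two parts.

\emph{Step 2: the density between three parts is near $0$ or $1$.}
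Let $i,j,k$ be distinct. Consider the quadruples
\[
(x,x',y,z)\in V_i\times V_i\times V_j\times V_k
\qquad\text{with}\qquad xyz\in H,\quad x'yz\notin H .
\]
By Step 1, apart from a set of measure $O(\eta)$, they satisfy $x,x',y\in F_z$
and $xx'z\notin H$. Then $xy$ is an edge of $L_z[F_z]$, and $x'x,x'y$ are
non-edges. So one of these three pairs lies in $X_z\cup Y_z$. Hence all the
quadruples under consideration have total measure $O(\eta)$.

Choose two independent uniform elements of $V_i\times V_j\times V_k$, and pass
from one to the other by changing one coordinate at a time. By the previous
paragraph and symmetry, each change alters membership in $H$ with probability
$O(\eta)$. So the density $p_{ijk}$ of $H$ in $V_i\times V_j\times V_k$
satisfies $p_{ijk}(1-p_{ijk})=O(\eta)$.

Let $P$ consist of the triples $ijk$ with $p_{ijk}>1/2$. Then only
$O(\eta n^3)$ triples are bad or missing.

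\emph{Step 3: $P$ is a plane $3$-graph.}
If we choose a uniformly random vertex in each part, the chosen vertices span a
copy of $P$ with probability $1-O(\eta)>0$. So $P$ is $J_{t+1}$-free.
Applying Lemma~\ref{lem:basic}(c) and Corollary~\ref{cor:upper} inside the parts
gives
\[
\rho-\eta=\lambda\le\frac{6|P|}{N^3}+\frac\rho{N^2}+O(\sqrt\eta).
\]
Both $6|P|$ and $\rho(N^3-N)=N(N-1)q^2$ are integers. For small $\eta_0$ it
follows that
\[
6|P|\ge\rho(N^3-N)=N\tau(N-1)^2 .
\]
So the links of $P$ have on average at least $\tau(N-1)^2/2$ edges. The link of
$i$ is a $K_{t+1}$-free graph on the $N-1=tq$ vertices other than $i$. By the
equality case of Tur\'an's theorem, every link is complete $t$-partite with
parts of size $q$.

For distinct $i,j\in[N]$, let $\ell(i,j)=\{k\in[N]:ijk\notin P\}$. This set
consists of $i$ and the part of the link of $i$ that contains $j$. So it has
$q+1$ elements, and $\ell(i,k)=\ell(i,j)$ for every
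$k\in\ell(i,j)\setminus\{i\}$. Clearly $\ell(i,j)=\ell(j,i)$. If $k,k'$ are
distinct elements of $\ell(i,j)$, with $k\ne i$ say, then
\[
\ell(i,j)=\ell(i,k)=\ell(k,i)=\ell(k,k').
\]
Thus the sets $\ell(i,j)$ are $(q+1)$-subsets of a set of $q^2+q+1$ points, and
any two points lie in exactly one of them. They are therefore the lines of a
projective plane of order $q$, and $P$ consists of its non-collinear triples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
By Corollary~\ref{cor:upper}, $\pl(t)\le\pi\le\rho$. If a plane of order $q$
exists, then Lemma~\ref{lem:basic}(c), applied to its plane $3$-graph, gives
$\pl(t)\ge\rho$. Conversely, suppose that $\pi=\rho$. By \eqref{eq:adm}, large
extremal $J_{t+1}$-free $3$-graphs satisfy the hypotheses of
Proposition~\ref{prop:stab}. Hence a plane of order $q$ exists.
\end{proof}

\section{Exact results and suspensions}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
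For a plane $3$-graph $P$, put
$\Lambda(n_1,\dots,n_N)=\sum_{\{i,j,k\}\in P}n_in_jn_k$. Write $n_i=n/N+z_i$,
where $\sum_i z_i=0$. Every pair of points lies in $q^2$ edges of $P$, so
expanding gives
\begin{equation}\label{eq:expand}
\Lambda(n_1,\dots,n_N)=\frac\rho6\Bigl(1-\frac1{N^2}\Bigr)n^3
-\frac{q^2n}{2N}\sum_i z_i^2+\Lambda(z_1,\dots,z_N).
\end{equation}

Let $g(n)=\rho n^3/6-f(n)$, which is non-negative by Lemma~\ref{lem:basic}(c)
and Theorem~\ref{thm:density}. Choose integers $n_i$ with sum $n$ that are as
equal as possible. Then $\sum_i n_i^3=n^3/N^2+O(n)$. By substitution,
$f(n)\ge\Lambda(n_1,\dots,n_N)+\sum_i f(n_i)$. So \eqref{eq:expand} gives
$g(n)\le\sum_i g(n_i)+O(n)$, and hence $g(n)=O(n\log n)$.

Now let $H\in\mathcal C$ be extremal, with $n$ large. By \eqref{eq:adm},
Proposition~\ref{prop:stab} applies with $\eta=O(n^{-2}\log n)$. We obtain a
plane $3$-graph $P$ and parts $V_i$ of sizes $n_i=n/N+O(\sqrt{\log n})$, with
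$O(n\log n)$ bad or missing triples.

\emph{There are no bad or missing triples.}
Call an unordered pair of vertices \emph{heavy} if it lies in at least $10n/N$
missing triples. The number $h$ of heavy pairs is $O(\log n)$.

We claim that if $xyz$ is bad and neither $y$ nor $z$ lies in the part of $x$,
then $xy$ or $xz$ is heavy. Let $x\in V_p$. The $t$ lines through $p$ split
$V\setminus V_p$ into sets $B_1,\dots,B_t$, each of size $(q+o(1))n/N$.
Any two vertices in different sets $B_i$ form an edge of $H^*$ with $x$.
As $xyz$ is bad, $y$ and $z$ lie in the same set, say $B_t$.

Suppose that neither $xy$ nor $xz$ is heavy. Then each $B_i$ with $i<t$ contains
at least $(q-20-o(1))n/N$ vertices that are adjacent in $L_x$ to both $y$ and
$z$. Choose one such vertex $a_i$ uniformly and independently for each $i<t$.
There are only $o(n^2)$ missing triples, so with probability $1-o(1)$ no triple
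$xa_ia_j$ is missing. Then $y,z,a_1,\dots,a_{t-1}$ form a $K_{t+1}$ in $L_x$.
This contradiction proves the claim.

By the claim, a bad triple meeting three parts contains at least two heavy
pairs. There are at most $\binom h2$ such triples. A bad triple meeting two
parts consists of a heavy pair and a vertex that shares a part with one end of
that pair. There are at most $3hn/N$ such triples. On the other hand, two
distinct pairs lie in at most one common triple, so there are at least
$10hn/N-\binom h2$ missing triples. Therefore
\[
|H^*|-|H|\ge\frac{7hn}N-h^2 .
\]
Since $H^*\in\mathcal C$, $H$ is extremal and $h=O(\log n)$, we must have
$h=0$. So there are no bad triples, and extremality gives $H=H^*$. Each $H[V_i]$
is extremal, since otherwise we could substitute a member of $\mathcal C$ with
more edges.

\emph{The parts are balanced.}
Suppose that two part sizes differ by $d\ge2$, say $n_1-n_2=d$. Replace these
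sizes by $n_1-1$ and $n_2+1$, again using extremal $3$-graphs inside the parts.
The sum $\sum_i z_i^2$ decreases by $2(d-1)$. By \eqref{eq:expand}, $\Lambda$
increases by
\[
\frac{q^2(d-1)n}N+O(\log^{3/2}n).
\]
Deleting a vertex of minimum degree shows that
$f(n_1)-f(n_1-1)\le3f(n_1)/n_1$. Duplicating a vertex of maximum degree shows
that $f(n_2+1)-f(n_2)\ge3f(n_2)/n_2$. The ratio $f(m)/\binom m3$ is
non-increasing and at most $1$. So the number of edges inside the parts
decreases by at most
\[
\frac{3f(n_1)}{n_1}-\frac{3f(n_2)}{n_2}
\le\binom{n_1-1}2-\binom{n_2-1}2\le n_1d\le\frac{3(d-1)n}N .
\]
As $q^2>3$, the total number of edges increases when $n$ is large. This
contradicts extremality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The inequality follows from Lemma~\ref{lem:basic}(c) and
Corollary~\ref{cor:upper}. Towers attain it, by \eqref{eq:tower}. We prove by
induction on $n$ that equality forces $H$ to be a tower. The case $n=1$ is
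trivial.

Let $n\ge2$, and suppose that $H$ attains equality. By \eqref{eq:iterate}, so
does every iterate $H^{(j)}$. Hence these iterates are extremal and $\pi=\rho$.
By Theorem~\ref{thm:density}, a plane of order $q$ exists. For large $j$,
Theorem~\ref{thm:structure} writes $H^{(j)}$ as a substitution into a plane
$3$-graph $P$, with $N$ parts whose sizes differ by at most one.

By definition we also have $H^{(j)}=H[H^{(j-1)},\dots,H^{(j-1)}]$, with $n$
blocks of size $n^{j-1}$. Two vertices in one block lie together in at most
$n^{j-1}\le n^j/2$ edges. Two vertices in different parts lie together in
$(q^2/N+o(1))n^j>n^j/2$ edges. So every part is a union of blocks. As the part
sizes differ by at most one, each part consists of exactly $n/N$ blocks.

Taking one vertex from each block, we see that $H$ is isomorphic to
$P[H_1,\dots,H_N]$, where each $H_i$ is $J_{t+1}$-free and has $n/N$ vertices.
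By \eqref{eq:tower} and the inequality already proved, every $H_i$ attains
equality. By induction the $H_i$ are towers. They have the same number of
vertices, and hence the same height, so $H$ is a tower.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:susp}]
The $3$-graph $S^3(G)$ is contained in a blow-up of $J_{t+1}$, and taking a
blow-up does not change the Tur\'an density \cite[Theorem~2.2]{Kee}.
A $3$-graph with $t$-partite links contains no $S^3(G)$. So
$\pl(t)\le\pi(S^3(G))\le\pi(J_{t+1})$, and Theorem~\ref{thm:density} gives
$\pi(S^3(G))=\rho$.

Averaging over the links of $(r-3)$-sets gives $\pi(S^r(G))\le\rho$. For the
lower bound we use the construction of Ellis, Ivan and Leader \cite{EIL}.
Label the vertices by independent uniformly random vectors in $\mathbb F_q^r$,
and take the $r$-sets whose labels form a basis. The link of every $(r-2)$-set
is $t$-partite, because a two-dimensional space over $\mathbb F_q$ has $t$
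one-dimensional subspaces. The expected density is at least
\[
\prod_{i\ge1}(1-q^{-i})=1-\frac1t-\frac2{t^2}+O(t^{-3}).
\]
Together with \eqref{eq:rho}, this proves the corollary.
\end{proof}

\section{What remains open}

We have not optimised the threshold $100$. Some lower bound on $t$ is needed,
since the inequality $\pl(t)\le\rho$ fails for $t=2$ \cite{Yang}. Our results do
not cover $3\le t\le99$. In particular, they do not settle the conjecture
$\pi(J_4)=1/2$ of \cite{BLM}. When $t\ge100$ and no projective plane of order
$t-1$ exists, we prove only a strict upper bound. By Theorem~\ref{thm:density},
an exact evaluation of $\pl(t)$ or $\pi(J_{t+1})$ for all $t\ge100$ would
determine which integers $q\ge99$ are orders of projective planes.

\end{document}
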